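\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\T}{\mathcal T}
\newcommand{\CC}{\mathcal C}
\newcommand{\Sc}{\mathcal S}
\newcommand{\K}{\mathcal K}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\car}{\mathbf 1}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\scal}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{rem}{Remark}[section]

\begin{document}
\title{A sharp Brenier theorem on configuration space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Monge--Kantorovich problem between point processes on $\R^k$, finite or not, for the quadratic matching cost. We determine exactly the laws from which there is an optimal map to every law at finite distance. They are those under which, almost surely, no coordinate of an atom equals a given difference of semiconcave functions of all the other coordinates. The optimal measure is then unique, and the optimal displacements are precisely the $L^2$-limits of gradients of bounded $c$-concave functions. The limit cannot be avoided, since Kantorovich potentials may fail to exist between two Poisson processes. The criterion is met by the zeros of the planar Gaussian analytic function and by some processes which are determined by their restriction to a half-line. It is never met by a stealthy process.
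\end{abstract}
\maketitle

\section{Introduction}

By the theorem of Brenier \cite{Bre91}, the quadratic transportation problem on $\R^k$ has a unique solution, induced by the gradient of a convex function, when the initial measure is absolutely continuous. The exact hypothesis is now known. Zaj\'\i\v cek \cite{Zaj79} showed that a convex function is differentiable outside countably many graphs of differences of convex functions. Gigli \cite{Gig11} proved that a measure has a unique optimal plan to every target, induced by a map, if and only if it charges none of these graphs.

Decreusefond \cite{Dec08} carried Brenier's theorem over to point processes. The cost between two configurations is half the least sum of squared displacements which takes one to the other. His initial law is simple, quasi-invariant under compactly supported flows, and regular, which means that its Janossy measures are absolutely continuous. For infinite processes, regularity is used for the conditional laws in compact windows given the outside, following the method of Feyel and \"Ust\"unel \cite{FU04} on the Wiener space. He obtains a unique optimal measure, induced by a map, whenever the Wasserstein distance is finite. For finite processes he also shows that the map is $\Id-\nabla^\Gamma F$ for a $c$-concave function $F$.

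The finite case was applied to determinantal processes in \cite{DM20}, and the geometry attached to this cost has been studied at length, see \cite{RS99,EH15,DS22}. A different problem, with a cost per unit volume, is treated in \cite{EHJM23}. For laws of random probability measures, where the cost is finite, Pinzi and Savar\'e \cite{PS25} solve the Monge problem under nearly optimal conditions by lifting it to a Hilbert space. As far as we know, the result of \cite{Dec08} has remained the most general one for infinite configurations. It leaves out processes whose conditional laws are singular, such as the zeros of the Gaussian analytic function \cite{GP17}, and it does not identify the map as a gradient.

Our purpose is to replace these hypotheses by a necessary and sufficient condition. We make no assumption on the initial law $\mu$, and none on the target beyond finiteness of the cost. Theorem \ref{thm:main} states that optimal maps from $\mu$ always exist, and are then unique, if and only if $\mu$ charges no \emph{hypersurface}. A hypersurface is a set on which one coordinate of one atom is a difference of two semiconcave functions of everything else. Theorem \ref{thm:gradient} describes all the optimal maps. They are the maps $\Id-w$, where $w$ is an $L^2$-limit of gradients of bounded $c$-concave functions.

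For finite processes, the first statement is essentially Gigli's theorem on the quotients of $(\R^k)^n$ by permutations. Its proof starts from a Kantorovich potential, and this is what is missing for infinite processes. The cost then takes the value $+\infty$ on most pairs, a situation in which duality is known to be delicate \cite{BGMS09}. In fact we shall exhibit two Poisson processes with smooth intensities between which no measurable potential exists. We get around this by working with a maximizing sequence of the dual problem. Such a sequence may diverge. However, after subtracting from each term a regularization of the Lasry--Lions type \cite{LL86} and truncating, we obtain in the limit bounded $c$-concave functions which are singular wherever mass is split (Lemma \ref{lem:key}).

Section \ref{sec:prelim} fixes the setting. Section \ref{sec:concave} deals with $c$-concave functions and their singular sets, and involves no measure. The two main theorems are proved in Section \ref{sec:main}. In Section \ref{sec:examples} we recover the existence and uniqueness statements of \cite{Dec08} and treat Poisson processes, Gaussian zeros, stationary processes and perturbed lattices. The last example shows that absolute continuity of the conditional laws is far from necessary, while absolute continuity of all the local marginals is not sufficient.

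\section{Preliminaries}\label{sec:prelim}

Let $Y$ be a Polish space and let $c:Y\times Y\to[0,+\infty]$ be lower semicontinuous. For probability measures $\mu$ and $\nu$ on $Y$, we write $\Sigma(\mu,\nu)$ for the set of their couplings and
\[
\T_c(\mu,\nu)=\inf_{\gamma\in\Sigma(\mu,\nu)}\int c\dd\gamma .
\]
The infimum is attained, and the minimizers are called optimal measures. Moreover \cite[Theorem 1.3]{Vil03},
\begin{equation}\label{eq:duality}
\T_c(\mu,\nu)=\sup\Bigl\{\int F\dd\mu+\int G\dd\nu:\ F,G\in C_b(Y),\ F+G\le c\Bigr\},
\end{equation}
where $F+G\le c$ means $F(x)+G(y)\le c(x,y)$ for all $x,y$. A coupling is induced by a map $T$ if it equals $(\Id,T)_\#\mu$.

We shall use two facts about a Borel subset of a product of two Polish spaces \cite[Theorems 15.1 and 18.1]{Kec95}. If its sections have at most one point, it is the graph of a Borel map defined on a Borel set (Lusin--Souslin). If its sections are nonempty, then for any probability measure on the first factor it contains almost all of the graph of some Borel map (Jankov--von Neumann).

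From now on $X=\R^k$, and $\Gamma$ is the Polish space of integer-valued Radon measures on $X$ with the vague topology. A configuration $\eta\in\Gamma$ may be finite or infinite, and may have multiple atoms. We write $\eta=\sum_{i\in I(\eta)}\varepsilon_{x_i}$ with $I(\eta)=\{i\ge1: i\le\eta(X)\}$. The atoms are listed by increasing norm and ties are broken lexicographically, so the $x_i$ are Borel functions of $\eta$. Let $H$ be the Hilbert space of square-summable sequences in $X$, and let $H_\eta$ be the subspace of those supported by $I(\eta)$. For $h\in H$ we set
\[
\eta\oplus h=\sum_{i\in I(\eta)}\varepsilon_{x_i+h_i},\qquad \eta\ominus h=\eta\oplus(-h).
\]
The map $(\eta,h)\mapsto\eta\oplus h$ is Borel. For fixed $\eta$, it sends weakly convergent sequences to vaguely convergent ones. The cost of \cite{Dec08} is
\[
c(\eta,\omega)=\inf\bigl\{\tfrac12\|p\|^2:\ p\in H_\eta,\ \eta\ominus p=\omega\bigr\},\qquad \inf\emptyset=+\infty .
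\]
It is symmetric and lower semicontinuous \cite{RS99}. When it is finite the infimum is attained, by weak compactness, and we say that a minimizer $p$ \emph{realizes} $c(\eta,\omega)$. For $g\in H_\eta$, the sequence $(x_i+g_i)$ differs from the enumeration of $\eta\oplus g$ by a permutation. Hence
\begin{equation}\label{eq:lift}
c(\eta\oplus g,\omega)=\inf\bigl\{\tfrac12\|h-g\|^2:\ h\in H_\eta,\ \eta\oplus h=\omega\bigr\}.
\end{equation}
In particular $\sqrt c$ satisfies the triangle inequality. By gluing couplings, so does the Wasserstein distance $W=\sqrt{2\T_c}$.

\section{Concave functions on configuration space}\label{sec:concave}

For $F:\Gamma\to\R$ and $\eta\in\Gamma$, let $F_\eta(h)=F(\eta\oplus h)$, $h\in H_\eta$. We denote by $\CC$ the space of bounded Borel functions $F$ such that every $F_\eta$ is continuous. It contains $C_b(\Gamma)$. The $c$-transform of $F\in\CC$ is $F^c(\omega)=\inf_\eta\bigl(c(\eta,\omega)-F(\eta)\bigr)$. The transform reverses order, and $-\sup F\le F^c\le -F$ and $F^{cc}\ge F$. By \eqref{eq:lift},
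\begin{equation}\label{eq:transform}
F^c(\eta\oplus g)=\inf_{h\in H_\eta}\bigl(\tfrac12\|h-g\|^2-F_\eta(h)\bigr),\qquad g\in H_\eta .
\end{equation}
A function is $c$-concave if it is an infimum of functions $c(\cdot,\omega)+a$, with $\omega\in\Gamma$ and $a\in\R$.

\begin{defn}
For $\lambda>0$, $\Sc_\lambda$ is the set of bounded Borel functions $F$ such that $F_\eta-\frac\lambda2\|\cdot\|^2$ is concave on $H_\eta$ for every $\eta$. For such an $F$, the set $\partial F(\eta)$ of supergradients consists of the $p\in H_\eta$ for which
\begin{equation}\label{eq:super}
F_\eta(h)\le F(\eta)+\scal ph+\tfrac\lambda2\|h\|^2\quad\text{for all }h\in H_\eta .
\end{equation}
\end{defn}

A locally bounded concave function on a Hilbert space is continuous and superdifferentiable. Thus $\Sc_\lambda\subset\CC$, and $\partial F(\eta)$ is convex and nonempty. The right derivative of $t\mapsto F_\eta(th)$ at $0$ is the minimum of $\scal ph$ over $\partial F(\eta)$, so $\partial F(\eta)$ does not depend on $\lambda$. Taking $h=-p/\lambda$ in \eqref{eq:super} gives $\|p\|^2\le2\lambda(\sup F-\inf F)$. It follows that the $F_\eta$ are Lipschitz, uniformly in $\eta$. The set $\Sc_\lambda$ is convex, and it is stable under finite minima and under lower limits of uniformly bounded sequences.

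We say that $F$ is differentiable at $\eta$ if $\partial F(\eta)$ has only one element, which we denote by $\nabla^\Gamma F(\eta)$. For simple $\eta$, the space $H_\eta$ is $L^2(\eta;X)$ and this is the gradient of \cite{AKR98}. We write $N_F$ for the set where $F$ is not differentiable. It is the set where one of the countably many partial derivatives of $F_\eta$ at $0$ fails to exist. So $N_F$ is Borel, and $\nabla^\Gamma F$ is Borel on its complement.

\begin{lemma}\label{lem:basic}
\begin{enumerate}[(i)]
\item If $F\in\CC$, then $F^c\in\Sc_1$.
\item Let $F\in\Sc_1$ and $\partial^cF=\{(\eta,\omega):F(\eta)+F^c(\omega)=c(\eta,\omega)\}$. Then $p\in\partial F(\eta)$ if and only if $(\eta,\eta\ominus p)\in\partial^cF$ and $p$ realizes $c(\eta,\eta\ominus p)$.
\item $\Sc_1$ is the set of bounded Borel $c$-concave functions.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By continuity, $F^c(\eta)$ is the infimum of $\frac12\|h\|^2-F(\eta\oplus h)$ over a countable dense subset of $H$, so $F^c$ is Borel. By \eqref{eq:transform}, $(F^c)_\eta-\frac12\|\cdot\|^2$ is an infimum of affine functions.

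(ii) Put $\omega=\eta\ominus p$. Inequality \eqref{eq:super} with $\lambda=1$ says that the infimum in \eqref{eq:transform} for $g=-p$ is attained at $h=0$, that is, $F(\eta)+F^c(\omega)=\frac12\|p\|^2$. Since $F(\eta)+F^c(\omega)\le c(\eta,\omega)\le\frac12\|p\|^2$ always holds, this is the claim.

(iii) If $F\in\Sc_1$, then $F=F^{cc}$ by (ii), because $\partial F(\eta)$ is nonempty. The converse follows from \eqref{eq:lift}, as in (i).
\end{proof}

We next describe the sets $N_F$. For $x\in X$ and $1\le j\le k$, let $x^j$ be the $j$-th coordinate of $x$ and let $\hat x^j\in\R^{k-1}$ be the vector of the others.

\begin{defn}
A function $\phi:\R^{k-1}\times\Gamma\to\R$ is \emph{semiconcave} if it is bounded and Borel and if, for some $\lambda>0$ and all $\xi\in\Gamma$, the function $(z,h)\mapsto\phi(z,\xi\oplus h)-\frac\lambda2(|z|^2+\|h\|^2)$ is concave on $\R^{k-1}\times H_\xi$. A \emph{hypersurface} is a set of the form
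\[
S=\bigl\{\eta:\ x^j=\phi(\hat x^j,\eta-\varepsilon_x)-\psi(\hat x^j,\eta-\varepsilon_x)\ \text{for some atom $x$ of }\eta\bigr\},
\]
where $1\le j\le k$ and $\phi,\psi$ are semiconcave.
\end{defn}

Hypersurfaces are Borel sets. As above, a semiconcave function is Lipschitz in $(z,h)$. The first half of the next proof is the argument of \cite{Zaj79}.

\begin{lemma}\label{lem:cover}
Every set $N_F$, $F\in\Sc_1$, is covered by countably many hypersurfaces. Every hypersurface is covered by countably many sets $N_F$, $F\in\Sc_1$.
\end{lemma}

\begin{proof}
Let $F\in\Sc_1$ and fix $j$. Write $(t,z)$ for the point $x$ with $x^j=t$ and $\hat x^j=z$. For rational $a$, set
\[
\phi_a(z,\xi)=\sup_{t\in\R}\bigl(F(\xi+\varepsilon_{(t,z)})-\tfrac12t^2-at\bigr).
\]
This function is bounded, and it is Borel since rational $t$ suffice. It is semiconcave, because maximizing a jointly concave function in one variable leaves a concave function. If $\eta\in N_F$, there are an index $j$ and an atom $(t_0,z)$ such that, with $\xi=\eta-\varepsilon_{(t_0,z)}$, the concave function $t\mapsto F(\xi+\varepsilon_{(t,z)})-\frac12t^2$ is not differentiable at $t_0$. Choose rationals $a<b$ in its superdifferential at $t_0$. Both suprema are attained at $t_0$, so $t_0=(\phi_a-\phi_b)(z,\xi)/(b-a)$. This proves the first assertion.

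Now let $S$ be given by $j,\phi,\psi$, with a common constant $\lambda$. Put
\[
u(x,\xi)=\min\bigl(x^j+\psi(\hat x^j,\xi),\ \phi(\hat x^j,\xi)\bigr),
\]
so that $|u(x,\xi)|\le C+|x|$. For a rational point $a\in X$ and integers $m,r\ge1$, define
\[
F(\eta)=\min\Bigl(r,\ \inf_{i\in I(\eta)}\bigl(m|x_i-a|^2+u(x_i,\eta-\varepsilon_{x_i})\bigr)\Bigr).
\]
This function is bounded and Borel. We have $F_\eta=\min(r,\inf_i\Theta_i)$, where
\[
\Theta_i(h)=m|x_i+h_i-a|^2+u\Bigl(x_i+h_i,\sum_{l\ne i}\varepsilon_{x_l+h_l}\Bigr).
\]
Each $\Theta_i-\frac{\lambda+2m}2\|\cdot\|^2$ is concave, so $F/(\lambda+2m)\in\Sc_1$.

Let $\eta\in S$, and let $x=x_i$ be an atom which satisfies the equation of $S$. Choose $a$ strictly closer to $x$ than to any atom $y\neq x$. By local finiteness, there is $\delta>0$ with $|y-a|^2-|x-a|^2\ge\delta(1+|y|)$ for all these $y$. Taking $m$ large, and then $r$ large, we get $F(\eta)=\Theta_i(0)$. Now $\Theta_i$ is the minimum of two functions which agree at $0$ and whose partial derivatives in $h_i^j$ differ by $1$ there. Both lie above $F_\eta$ and touch it at $0$, so a supergradient at $0$ of either one belongs to $\partial F(\eta)$. Hence $\eta\in N_F$.
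\end{proof}

The following notion will replace the supergradients of a Kantorovich potential.

\begin{defn}
Let $\lambda>0$ and let $(F_n)$ be a sequence in $\CC$. A vector $p\in H_\eta$ is an \emph{asymptotic supergradient} of $(F_n)$ at $\eta$, with constant $\lambda$, if there are numbers $\delta_n\to0$ such that, for all large $n$,
\begin{equation}\label{eq:asym}
F_n(\eta\oplus h)\le F_n(\eta)+\scal ph+\lambda\|h\|^2+\delta_n\quad\text{for all }h\in H_\eta .
\end{equation}
\end{defn}

No uniform bound on the $F_n$ is required, and no convergence.

\begin{lemma}\label{lem:key}
Given $\lambda$ and $(F_n)$, there are functions $K_M\in\Sc_1$, $M\ge1$, such that $(F_n)$ has at most one asymptotic supergradient with constant $\lambda$ at each $\eta\notin\bigcup_MN_{K_M}$.
\end{lemma}

\begin{proof}
Dividing $F_n$ by $4\lambda$, we may assume that $\lambda=1/4$. For integers $M\ge1$, set
\[
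U_n=\tfrac12(F_n+F_n^c),\qquad K_{n,M}=\bigl(\min(U_n^c,M)\bigr)^c,\qquad K_M=\liminf_{n\to\infty}K_{n,M}.
\]
We have $U_n\in\CC$ and $U_n\le0$, hence $0\le\min(U_n^c,M)\le M$. By Lemma \ref{lem:basic}, $K_{n,M}\in\Sc_1$. Moreover $-M\le K_{n,M}\le0$ and $K_{n,M}\ge U_n^{cc}\ge U_n$. In particular $K_M\in\Sc_1$.

Suppose that $p^1\ne p^2$ both satisfy \eqref{eq:asym} at $\eta$. We may take the same $\delta_n\ge0$ for both, and we consider only large $n$. Choose $g_n\in H_\eta$ with
\begin{equation}\label{eq:gn}
\tfrac12\|g_n\|^2-F_n(\eta\oplus g_n)\le F_n^c(\eta)+1/n .
\end{equation}
Adding \eqref{eq:asym} for $p^1$ and $h=g_n$, we find
\[
\tfrac14\|g_n\|^2-\scal{p^1}{g_n}-\delta_n\le2U_n(\eta)+1/n\le1/n .
\]
So the sequences $(g_n)$ and $(U_n(\eta))$ are bounded. By \eqref{eq:transform} and \eqref{eq:gn},
\[
F_n^c(\eta\oplus h)\le\tfrac12\|h-g_n\|^2-F_n(\eta\oplus g_n)\le F_n^c(\eta)-\scal{g_n}h+\tfrac12\|h\|^2+1/n .
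\]
Put $q_n^l=(p^l-g_n)/2$ for $l=1,2$, and $\delta_n'=(\delta_n+1/n)/2$. Averaging the last inequality with \eqref{eq:asym} gives
\begin{equation}\label{eq:Un}
U_n(\eta\oplus h)\le U_n(\eta)+\scal{q_n^l}h+\tfrac12\|h\|^2+\delta_n' .
\end{equation}

The numbers $b_n^l=\frac12\|q_n^l\|^2-U_n(\eta)$ are bounded, so we can fix an integer $M$ larger than all of them. By \eqref{eq:transform} and \eqref{eq:Un}, $U_n^c(\eta\ominus q_n^l)\ge b_n^l-\delta_n'$. The same lower bound holds for $\min(U_n^c,M)$ at this point. Therefore
\begin{align*}
K_{n,M}(\eta\oplus h)&\le\tfrac12\|h+q_n^l\|^2-b_n^l+\delta_n'\\
&\le K_{n,M}(\eta)+\scal{q_n^l}h+\tfrac12\|h\|^2+\delta_n',
\end{align*}
where we used $U_n\le K_{n,M}$. Take a subsequence along which $K_{n,M}(\eta)\to K_M(\eta)$ and $g_n$ converges weakly to some $g$. A lower limit can only increase along a subsequence, so
\[
K_M(\eta\oplus h)\le K_M(\eta)+\tfrac12\scal{p^l-g}h+\tfrac12\|h\|^2\quad\text{for all }h\in H_\eta .
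\]
Thus $(p^1-g)/2$ and $(p^2-g)/2$ are distinct elements of $\partial K_M(\eta)$.
\end{proof}

\section{Transport regular point processes}\label{sec:main}

Let $L^2(\mu;T\Gamma)$ be the Hilbert space of classes of Borel maps $w:\Gamma\to H$ such that $w(\eta)\in H_\eta$ and $\|w\|_\mu^2=\int\|w\|^2\dd\mu<\infty$. To such a field we associate the map
\[
T_w(\eta)=\eta\ominus w(\eta)=\sum_{i\in I(\eta)}\varepsilon_{x_i-w_i(\eta)} .
\]
Our main result is the following.

\begin{theorem}\label{thm:main}
For any probability measure $\mu$ on $\Gamma$, the following are equivalent.
\begin{enumerate}[(a)]
\item For every $\nu$ with $\T_c(\mu,\nu)<\infty$, there is exactly one optimal measure, and it is induced by a map.
\item For every $\nu$ with $\T_c(\mu,\nu)<\infty$, some optimal measure is induced by a map.
\item Every bounded Borel $c$-concave function is differentiable $\mu$-almost everywhere.
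\item $\mu(S)=0$ for every hypersurface $S$.
\end{enumerate}
In this case the optimal map from $\mu$ to $\nu$ is $T_w$ for a field $w\in L^2(\mu;T\Gamma)$ such that, for $\mu$-almost every $\eta$, $w(\eta)$ is the only vector which realizes $c(\eta,T_w\eta)$.
\end{theorem}

We call $\mu$ \emph{transport regular} when these conditions hold, and we call $w$ the \emph{optimal field} from $\mu$ to $\nu$.

\begin{proof}
The equivalence of (c) and (d) is Lemma \ref{lem:cover}, and (a) implies (b).

\emph{(c) implies (a).} Assume that $\T_c(\mu,\nu)<\infty$. Call a sequence $(F_n,G_n)$ \emph{maximizing} if $F_n\in\Sc_1$, $G_n$ is bounded and Borel, $F_n+G_n\le c$, and
\[
\int F_n\dd\mu+\int G_n\dd\nu\ge\T_c(\mu,\nu)-2^{-n}.
\]
Such a sequence exists: take pairs from \eqref{eq:duality} and replace $F$ by $G^c$. Let $Z$ be the Borel set of pairs $(\eta,p)$, $p\in H_\eta$, such that
\[
\delta_n(\eta,p):=\tfrac12\|p\|^2-F_n(\eta)-G_n(\eta\ominus p)\longrightarrow0 .
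\]
By \eqref{eq:lift},
\begin{align*}
F_n(\eta\oplus h)&\le\tfrac12\|h+p\|^2-G_n(\eta\ominus p)\\
&=F_n(\eta)+\scal ph+\tfrac12\|h\|^2+\delta_n(\eta,p).
\end{align*}
Hence $p$ is an asymptotic supergradient at $\eta$, with constant $1/2$, whenever $(\eta,p)\in Z$. By Lemma \ref{lem:key} and (c), there is a $\mu$-null Borel set $N$ outside which the sections of $Z$ have at most one point. So $Z\setminus(N\times H)$ is the graph of a Borel map $w$, which we extend by $0$.

Let $\gamma$ be any optimal measure. The nonnegative function $c-F_n-G_n$ has $\gamma$-integral at most $2^{-n}$, so it tends to $0$ almost surely. Thus, for $\gamma$-almost every $(\eta,\omega)$, we have $\eta\notin N$, $c(\eta,\omega)<\infty$, and $(\eta,p)\in Z$ for every $p$ which realizes $c(\eta,\omega)$. Every such $p$ equals $w(\eta)$. Consequently $\gamma=(\Id,T_w)_\#\mu$ and $\frac12\|w\|_\mu^2=\T_c(\mu,\nu)$. As $w$ does not depend on $\gamma$, this proves (a) and the last assertion.

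\emph{(b) implies (c).} Suppose that $\mu(N_F)>0$ for some $F\in\Sc_1$. Dividing $F$ by $2$, we may assume that $F\in\Sc_{1/2}$. The set $\{(\eta,p):p\in\partial F(\eta)\}$ is Borel by Lemma \ref{lem:basic}. A convex subset of a Hilbert space with more than one point is not contained in a sphere. By measurable selection, there are therefore bounded Borel fields $w^1,w^2$ such that, almost everywhere,
\[
w^1(\eta),w^2(\eta)\in\partial F(\eta),\qquad \|w^1(\eta)\|\ne\|w^2(\eta)\|\ \text{ if }\eta\in N_F .
\]
Let $\gamma=\frac12(\Id,T_{w^1})_\#\mu+\frac12(\Id,T_{w^2})_\#\mu$, and let $\nu$ be its second marginal. By Lemma \ref{lem:basic}, $c(\eta,T_{w^l}\eta)=\frac12\|w^l(\eta)\|^2$. So the two images differ almost everywhere on $N_F$, and $\gamma$ is not induced by a map.

By the same lemma, $\gamma$ is concentrated on $\partial^cF$. Its cost is thus $\int F\dd\mu+\int F^c\dd\nu$, which is finite and is a lower bound for the cost of any coupling. So $\gamma$ is optimal, and every optimal measure is concentrated on $\partial^cF$.

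Now let $(\eta,\omega)\in\partial^cF$, and write $\eta=\omega\oplus g$ with $\frac12\|g\|^2=c(\eta,\omega)$. Then $g$ minimizes $\frac12\|\cdot\|^2-F_\omega$ on $H_\omega$. This function is strictly convex because $F\in\Sc_{1/2}$, so $\omega$ determines $\eta$. Hence $\partial^cF$ is the graph of a Borel function of $\omega$, and it carries only one probability measure with second marginal $\nu$. The only optimal measure is therefore $\gamma$, and (b) fails.
\end{proof}

\begin{rem}
The theorem remains true if $\mu$ and $\nu$ are required to be simple, as in \cite{Dec08}. Indeed, let $\eta$ be simple, $F\in\Sc_{1/2}$ and $p\in\partial F(\eta)$. Applying \eqref{eq:super} to the vector $h$ which exchanges two atoms $x_i$ and $x_l$ gives $\scal{p_i-p_l}{x_i-x_l}\le\frac12|x_i-x_l|^2$. So $\eta\ominus p$ is simple, and the measure $\nu$ constructed above is simple whenever $\mu$ is.
\end{rem}

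We turn to the form of the optimal field. Bounded potentials are obtained by truncating the cost. Their existence is classical, and we include the argument because we need them to be in $\Sc_1$.

\begin{lemma}\label{lem:trunc}
Let $\mu$ be transport regular, let $\nu$ be arbitrary, and let $c_M=\min(c,M)$ with $M>0$. There are $F\in\Sc_1$ and a bounded Borel function $G$ such that $F+G\le c_M$ and
\[
\tfrac12\|\nabla^\Gamma F\|_\mu^2\le\T_{c_M}(\mu,\nu)=\int F\dd\mu+\int G\dd\nu .
\]
\end{lemma}

\begin{proof}
Take pairs $(F_n,G_n)$ which approach the supremum in \eqref{eq:duality} for $c_M$, normalized by $\sup G_n=0$. Replace $F_n$ by $\min(G_n^c,M)$, and then $G_n$ by $\max(G_n,-M)$. These changes increase the functions and preserve the constraint. We now have $F_n\in\Sc_1$, $0\le F_n\le M$ and $-M\le G_n\le0$. By Mazur's lemma in $L^2(\mu)\times L^2(\nu)$, after passing to convex combinations we may assume that $F_n$ converges $\mu$-almost everywhere and $G_n$ converges $\nu$-almost everywhere. Then $F=\liminf F_n\in\Sc_1$ and $G=\liminf G_n$ satisfy $F+G\le c_M$ and the required equality.

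Let $\gamma$ be optimal for $c_M$. For $\gamma$-almost every $(\eta,\omega)$, the function $F$ is differentiable at $\eta$ and $F(\eta)+G(\omega)=c_M(\eta,\omega)$. If $c(\eta,\omega)<M$, then $(\eta,\omega)\in\partial^cF$, since $G\le F^c$. Lemma \ref{lem:basic} then gives $\frac12\|\nabla^\Gamma F(\eta)\|^2=c(\eta,\omega)$. If $c(\eta,\omega)\ge M$, then $F(\eta)=M-G(\omega)\ge\sup F$, so $\nabla^\Gamma F(\eta)=0$. In both cases $\frac12\|\nabla^\Gamma F(\eta)\|^2\le c_M(\eta,\omega)$, and we integrate.
\end{proof}

\begin{theorem}\label{thm:gradient}
Let $\mu$ be transport regular, and let $\K_\mu$ be the closure of the convex set $\{\nabla^\Gamma F:F\in\Sc_1\}$ in $L^2(\mu;T\Gamma)$. Then $w\mapsto\nu_w=(T_w)_\#\mu$ is a bijection from $\K_\mu$ onto $\{\nu:\T_c(\mu,\nu)<\infty\}$. For $w\in\K_\mu$, the optimal field from $\mu$ to $\nu_w$ is $w$, and $\T_c(\mu,\nu_w)=\frac12\|w\|_\mu^2$.
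\end{theorem}

\begin{proof}
If $w=\nabla^\Gamma F$ with $F\in\Sc_1$, then $(\Id,T_w)_\#\mu$ is concentrated on $\partial^cF$. It is thus optimal, and $W(\mu,\nu_w)=\|w\|_\mu$. Since $W(\nu_w,\nu_{w'})\le\|w-w'\|_\mu$ by \eqref{eq:lift}, this identity extends to all $w\in\K_\mu$. As $c(\eta,T_w\eta)\le\frac12\|w(\eta)\|^2$, it forces $T_w$ to be optimal and $w(\eta)$ to realize $c(\eta,T_w\eta)$ almost everywhere. So $w$ is the optimal field from $\mu$ to $\nu_w$. In particular $w\mapsto\nu_w$ is injective on $\K_\mu$.

Conversely, let $\T_c(\mu,\nu)<\infty$ and let $w$ be the optimal field. For integers $M$, let $(F_M,G_M)$ be given by Lemma \ref{lem:trunc}. A bounded pair which is admissible for $c$ is admissible for $c_M$ when $M$ is large. Hence $\T_{c_M}(\mu,\nu)$ increases to $\T_c(\mu,\nu)$, by \eqref{eq:duality}. The fields $\nabla^\Gamma F_M$ are bounded in $L^2(\mu;T\Gamma)$, so a subsequence has a weak limit $\bar w$. By Mazur's lemma, there are finite convex combinations $(\tilde F_n,\tilde G_n)$ of the pairs $(F_M,G_M)$ which form a maximizing sequence and satisfy $\|\nabla^\Gamma\tilde F_n-\bar w\|_\mu\le2^{-n}$. Then $\bar w\in\K_\mu$, and $\nabla^\Gamma\tilde F_n\to\bar w$ almost everywhere. By \eqref{eq:super}, for almost every $\eta$,
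\[
\tilde F_n(\eta\oplus h)\le\tilde F_n(\eta)+\scal{\bar w(\eta)}h+\|h\|^2+\tfrac12\|\nabla^\Gamma\tilde F_n(\eta)-\bar w(\eta)\|^2 .
\]
So $\bar w(\eta)$ is an asymptotic supergradient of $(\tilde F_n)$ with constant $1$. The proof of Theorem \ref{thm:main} applies to any maximizing sequence and shows that $w(\eta)$ is one too. By Lemma \ref{lem:key}, $w=\bar w$ almost everywhere.
\end{proof}

\section{Poisson and rigid point processes}\label{sec:examples}

We first recover the existence and uniqueness statements of \cite{Dec08}, without quasi-invariance.

\begin{corollary}\label{cor:windows}
Let $\Lambda$ run through a sequence of bounded Borel sets which increases to $X$. Assume that, given $\eta|_{\Lambda^c}$ and $\eta(\Lambda)=n\ge1$, the law in $\R^{nk}$ of the atoms in $\Lambda$, taken in random order, almost surely vanishes on every set where one coordinate is a Lipschitz function of the others. Then $\mu$ is transport regular. This holds in particular if these conditional laws are absolutely continuous.
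\end{corollary}

\begin{proof}
Let $S$ be a hypersurface. Once $\eta|_{\Lambda^c}$ and $n$ are fixed, the configurations in which an atom of $\Lambda$ satisfies the equation of $S$ lie in $n$ sets of the above kind. Hence $\mu(S)=0$.
\end{proof}

\subsection{Example: Poisson processes without a potential}

For finite regular processes, the optimal field is the gradient of a single $c$-concave function \cite{Dec08}. We show that this does not extend to infinite processes, even if unbounded functions are allowed.

Let $\mu$ be the Poisson measure with Lebesgue intensity, which is transport regular by Corollary \ref{cor:windows}. Fix $\chi\in C_c^\infty(X;[0,1])$ equal to $1$ near the origin, and set
\[
f(x)=a(1+|x|^2)^{-k/4},\qquad f_n(x)=f(x)\chi(x/n).
\]
We choose $a\in(0,1]$ so small that the Hessians of $f$ and of all the $f_n$ have norm at most $1/2$. Note that $\nabla f\in L^2$, whereas $f\notin L^2$. Let $w(\eta)=(\nabla f(x_i))_i$. Then $\nu_w$ is the Poisson measure with intensity $(\Id-\nabla f)_\#\mathrm dx$.

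\begin{theorem}\label{thm:poisson}
The map $T=T_w$ is optimal from $\mu$ to $\nu_w$, and its cost is finite. However, there are no Borel function $F:\Gamma\to\R$ and Borel set $A$ with $\mu(A)=1$ such that
\begin{equation}\label{eq:potential}
F(\zeta)-F(\eta)\le c(\zeta,T\eta)-c(\eta,T\eta)\quad\text{for all }\eta,\zeta\in A .
\end{equation}
In particular, the dual problem has no maximizer in $L^1(\mu)\times L^1(\nu_w)$.
\end{theorem}

\begin{proof}
The function $\min(\int f_n\dd\eta,M)$ belongs to $\Sc_1$. Its gradient is $(\nabla f_n(x_i))_i$ where $\int f_n\dd\eta<M$, and it vanishes almost everywhere on the complement. Let $M\to\infty$, and then $n\to\infty$. Since $\nabla f_n\to\nabla f$ in $L^2(\mathrm dx)$, we obtain $w\in\K_\mu$, and Theorem \ref{thm:gradient} gives the first assertion.

Suppose that \eqref{eq:potential} holds. We may assume that $c(\eta,T\eta)=\frac12\|w(\eta)\|^2$ on $A$. Then
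\[
F(\eta\oplus h)-F(\eta)\le\scal{w(\eta)}h+\tfrac12\|h\|^2\quad\text{whenever }\eta,\ \eta\oplus h\in A .
\]
Let $\Lambda$ be the ball of radius $R$ centred at $0$. For almost every outside configuration $\xi$ and every $n$, the set $E$ of $y\in\Lambda^n$ with $\xi+\sum_i\varepsilon_{y_i}\in A$ has full Lebesgue measure. By Taylor's formula, the function $\Psi(y)=F(\xi+\sum_i\varepsilon_{y_i})-\sum_if(y_i)$ satisfies $|\Psi(y')-\Psi(y)|\le|y'-y|^2$ on $E$. Since $E$ is dense in a convex set, subdividing segments shows that $\Psi$ is constant on $E$.

Thus, given $\xi$ and $\eta(\Lambda)=n$, the variable $F$ is a constant plus $\sum_{i\le n}f(Y_i)$, where the $Y_i$ are independent and uniform in $\Lambda$. Let $\sigma_R^2=\Var f(Y_1)$. As $0\le f\le1$, the Berry--Esseen theorem bounds the conditional probability of $\{|F|\le L\}$ by $C(L+1)/(\sigma_R\sqrt n)$. Moreover
\[
|\Lambda|\,\sigma_R^2=\int_\Lambda f^2\dd x-\frac1{|\Lambda|}\Bigl(\int_\Lambda f\dd x\Bigr)^2\longrightarrow\infty ,
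\]
because the first term grows like $\log R$ and the second is bounded. Since $\eta(\Lambda)/|\Lambda|\to1$ in probability, we get $\mu(|F|\le L)=0$ for every $L$, which is absurd. Finally, a dual maximizer $(F,G)$ would satisfy $F(\eta)+G(T\eta)=c(\eta,T\eta)$ almost everywhere, and this implies \eqref{eq:potential}.
\end{proof}

\subsection{Example: zeros of the Gaussian analytic function}

Let $k=2$, and let $\mu$ be the law of the zero set of $\sum_{n\ge0}\xi_nz^n/\sqrt{n!}$, where the $\xi_n$ are independent standard complex Gaussian variables. Ghosh and Peres \cite[Theorems 1.3 and 1.4]{GP17} proved the following for every disc $\Lambda$. The zeros outside $\Lambda$ determine the number $n$ and the sum $s$ of the zeros inside. The conditional law of the latter, in random order, is equivalent to the Lebesgue measure on $\{y\in\Lambda^n:\sum_iy_i=s\}$. These laws are singular, so neither \cite{Dec08} nor Corollary \ref{cor:windows} applies.

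\begin{theorem}
The law of the zeros of the planar Gaussian analytic function is transport regular.
\end{theorem}

\begin{proof}
Let $F\in\Sc_1$ and fix the configuration outside a disc $\Lambda$. The restriction of $F$ to the affine space $\{\sum_iy_i=s\}$ is Lipschitz, hence differentiable almost everywhere. We apply this to discs which exhaust the plane. For $\mu$-almost every $\eta$, we find that $t\mapsto F_\eta(th)$ is differentiable at $0$ for every $h$ which moves two atoms by opposite coordinate vectors. All the elements of $\partial F(\eta)$ have the same scalar product with such an $h$. So, if $p,p'\in\partial F(\eta)$, the sequence $p_i-p_i'$ does not depend on $i$. It is square-summable and $\eta$ is infinite, hence $p=p'$. Condition (c) of Theorem \ref{thm:main} holds.
\end{proof}

\subsection{Example: stationary processes}

Linear statistics with small variance are the usual way to prove rigidity \cite{GP17}. They obstruct transport regularity if their gradients converge to a nonzero limit.

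\begin{lemma}\label{lem:linear}
Let $\mu$ be transport regular, let $f_m\in C_c^\infty(X)$ have uniformly bounded Hessians, and let $a_m\in\R$. For $\mu$-almost every $\eta$, the following holds: if $\int f_m\dd\eta-a_m\to0$ and $p_m=(\nabla f_m(x_i))_i$ converges to $p$ in $H_\eta$, then $p=0$.
\end{lemma}

\begin{proof}
Let $\lambda>0$ bound the Hessians. Set $L_m(\eta)=\int f_m\dd\eta-a_m$ and $F_m=\max(-m,\min(L_m,0))$, which belongs to $C_b(\Gamma)$. At a configuration $\eta$ with the two stated properties, $F_m(\eta)\to0$. Since $F_m\le0$, the zero vector is an asymptotic supergradient of $(F_m)$ with constant $\lambda$. So is $p$, because
\[
L_m(\eta\oplus h)\le\scal ph+\lambda\|h\|^2+L_m(\eta)+\|p_m-p\|^2/(2\lambda),
\]
and $-m\le\scal ph+\lambda\|h\|^2$ for all $h$ once $m\ge\|p\|^2/(4\lambda)$. We conclude by Lemma \ref{lem:key}.
\end{proof}

Let $\mu$ be translation invariant, with intensity $\rho>0$ and locally finite second moments. Its Bartlett spectrum is the symmetric tempered positive measure $\mathsf S$ such that $\Var\int f\dd\eta=\int|\hat f|^2\dd\mathsf S$ for $f\in C_c^\infty(X)$, see \cite[Section 8.2]{DVJ03}. The process is called stealthy if $\mathsf S$ vanishes on a neighbourhood of the origin, see \cite{GL18}.

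\begin{theorem}
If such a measure $\mu$ is transport regular, then the Lebesgue measure is absolutely continuous with respect to $\mathsf S$. In particular, no stealthy process and no process with singular spectrum is transport regular.
\end{theorem}

\begin{proof}
Otherwise there is a bounded symmetric Borel set $B$ with $|B|>0$ and $\mathsf S(B)=0$. Define $f$ by $\hat f=\car_B$. Choose real, even, smooth functions $\hat g_m$, supported in a fixed ball, which converge to $\car_B$ in $L^2(\mathsf S+\mathrm dx)$. The $g_m$ are real Schwartz functions with uniformly bounded Hessians, $\nabla g_m\to\nabla f$ in $L^2$, and $\int|\hat g_m|^2\dd\mathsf S\to0$. Since $C_c^\infty$ is dense in the Schwartz space, there are $f_m\in C_c^\infty$ with the same three properties.

Let $a_m=\rho\int f_m\dd x$. Along a subsequence, almost surely, $\int f_m\dd\eta-a_m\to0$ and $\int|\nabla f_m-\nabla f|^2\dd\eta\to0$. Lemma \ref{lem:linear} gives $\int|\nabla f|^2\dd\eta=0$ almost surely. Taking expectations, we get $\nabla f=0$, which is false.
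\end{proof}

\subsection{Example: Gaussian perturbations of a lattice}

In this last family the criterion can be made explicit. Let $(Z_n)_{n\in\Z}$ be a real centred stationary Gaussian sequence with spectral measure $\varsigma$. Thus $\Var\sum_na_nZ_n=\int_{-\pi}^{\pi}|\hat a|^2\dd\varsigma$ for finitely supported $a$, where $\hat a(\theta)=\sum_na_ne^{in\theta}$. Let $s$ be the density of the absolutely continuous part of $\varsigma$. We take $k=1$ and let $\mu$ be the law of
\[
\eta(Z)=\sum_{n\in\Z}\varepsilon_{x_n},\qquad x_n=n+\tfrac1\pi\arctan Z_n .
\]
Here we index the atoms, and the vectors of $H_\eta$, by $\Z$.

\begin{theorem}\label{thm:lattice}
This measure is transport regular if and only if $s>0$ almost everywhere.
\end{theorem}

\begin{proof}
Assume that $s>0$ almost everywhere. Then there is a countable dense set $D\subset\ell^2(\Z;\R)$ of vectors $h$ such that $\hat h$ vanishes outside $\{s>\delta\}$ for some $\delta=\delta(h)>0$. For $h\in D$, the Cauchy--Schwarz inequality gives $|\sum_na_nh_n|^2\le C_h\Var\sum_na_nZ_n$ for all finitely supported $a$. By the Cameron--Martin theorem, the laws of $Z+th$, $t\in\R$, are equivalent.

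Let $F\in\Sc_1$. The function $t\mapsto F(\eta(Z+th))$ is Lipschitz, hence differentiable at almost every $t$. By Fubini's theorem and the equivalence of the laws, it is almost surely differentiable at $t=0$. The displacement from $\eta(Z)$ to $\eta(Z+th)$ is $tu+O(t^2)$ in $\ell^2$, with $u_n=h_n/(\pi(1+Z_n^2))$. By \eqref{eq:super}, the derivative at $0$ equals $\scal pu$ for every $p\in\partial F(\eta(Z))$. Thus, almost surely, any two supergradients satisfy
\[
\sum_n\frac{p_n-p_n'}{1+Z_n^2}\,h_n=0\quad\text{for all }h\in D .
\]
Hence $p=p'$, and $\mu$ is transport regular.

Assume now that $s$ vanishes on a set of positive measure. There is then a symmetric Borel set $B$ with $|B|>0$ and $\varsigma(B)=0$. Define $h\in\ell^2\setminus\{0\}$ by $\hat h=\car_B$, and choose finitely supported real sequences $h^m$ with $\hat h^m\to\car_B$ in $L^2(\varsigma+\mathrm d\theta)$. Then $h^m\to h$ in $\ell^2$ and $\sum_nh_n^mZ_n\to0$ in quadratic mean. After extracting a subsequence, the latter convergence is almost sure, and $|h_n^m|\le g_n$ for a strictly positive sequence $g\in\ell^2$.

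Set $L_n=Lg_n^{-1/3}$. The probability of $\{|Z_n|\ge L_n\}$ is at most $CL^{-6}g_n^2$. So for large $L$, all the $L_n$ are at least $1$ and the event $E=\{|Z_n|<L_n\text{ for all }n\}$ has positive probability. Take $\vartheta\in C_c^\infty(\R)$ with $\vartheta(t)=t$ on $[-1,1]$, and define $f_m\in C_c^\infty(\R)$ by
\[
f_m(x)=h_n^mL_n\,\vartheta\bigl(\tan(\pi x)/L_n\bigr)\quad\text{for }|x-n|<\tfrac12 .
\]
On this interval $|f_m''|\le C|h_n^m|L_n^3\le CL^3$. On $E$ we have
\[
\int f_m\dd\eta=\sum_nh_n^mZ_n,\qquad f_m'(x_n)=\pi h_n^m(1+Z_n^2).
\]
Almost surely on $E$, the first quantity tends to $0$. Since $\sum_ng_n^2(1+Z_n^2)^2$ is almost surely finite, the second converges in $\ell^2$ to the nonzero vector $(\pi h_n(1+Z_n^2))_n$. By Lemma \ref{lem:linear}, $\mu$ is not transport regular.
\end{proof}

\begin{rem}
Take $\mathrm d\varsigma=e^{-1/|\theta|}\dd\theta$. Then $\int\log s=-\infty$, so by the Szeg\H o--Kolmogorov theorem each $Z_n$ lies in the closed span of the preceding variables. The whole configuration is thus determined by its restriction to a half-line $(-\infty,t)$, and its conditional law in any bounded window is a Dirac mass. Nevertheless $\mu$ is transport regular.

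Take instead $\mathrm d\varsigma=\car_{[-1,1]}\dd\theta$. All the finite-dimensional marginals of $Z$ are nondegenerate, so the restriction of the process to any bounded set has Janossy densities. Nevertheless there is a law at finite distance from $\mu$ to which no optimal map exists.
\end{rem}

\end{document}
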